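\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bL{\mathbf{L}}
\newcommand\one{\mathbf{1}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cW{\mathcal{W}}

\begin{document}

\title[Aleksandrov and Pucci estimates]
{Aleksandrov and Pucci estimates for Markov generators:
analytic and stochastic versions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_1,\dots,L_k$ generate independent reversible Markov processes on
arbitrary state spaces, or symmetric L\'evy processes in $\bR^d$. We prove
Aleksandrov's inequality for the operators $\sum a_i(x)L_i$ with measurable
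$a_i\ge0$. The dimension is replaced by $k$, and the constant is one. If
$\sum a_i=1$ and $a_i\ge\delta$, the critical exponent drops to Pucci's
number $k(1-(k-1)\delta)$, which is sharp. An on-diagonal heat kernel bound
then suffices to estimate maxima of subsolutions and occupation times.
\end{abstract}

\maketitle

In \cite{Kr} Krylov bounds solutions of nondivergence equations with
measurable coefficients, and occupation times of diffusions, by weighted
$L_d$- and $L_{d+1}$-norms. As in Aleksandrov's work, the exponents come
from the Monge--Amp\`ere equation, and hence from convexity in $\bR^d$. This
leaves two questions. Do such estimates survive where convexity is of no
help, as for jump processes, graphs, or fractals? And what determines the
exponent?

We answer these questions for
$$
L=a_1(x)L_1+\dots+a_k(x)L_k ,
$$
where the $a_i\ge0$ are only measurable. The $L_i$ are {\em arbitrary\/}
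symmetric Markov generators which either act on different factors of a
product space or are translation invariant on $\bR^d$. It turns out that the
exponent is the number $k$ of generators. With no ellipticity and no
geometric assumptions,
\begin{equation}\label{0.1}
s^k\,m(u>s)\le\int_{u>s}\prod_{i=1}^k(u-L_iu)_+\,dm,\qquad s>0,
\end{equation}
where $m$ is the invariant measure. One of the generators may even be
nonsymmetric, for instance $\partial_t$. If all of them are symmetric,
$\sum a_i=1$, and $a_i\ge\delta$, then $k$ can be lowered to any number
larger than
$$
p_\delta=k\big(1-(k-1)\delta\big).
$$
If, in addition, the heat kernel of $\sum L_i$ is $O(t^{-\nu})$, the
maximum of a subsolution is controlled by the $L_p$-norm of the free term
for $p>\max(\nu,p_\delta)$. Neither threshold can be decreased. For
example, a uniformly elliptic operator in $\bR^d$ whose coefficient matrix
takes at most $d/2$ values obeys the maximum estimate for all $p>d/2$, as
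the Laplacian does, however large its ellipticity ratio.

For second-order operators in $\bR^k$ the range $p>\max(k/2,p_\delta)$ was
conjectured by Pucci \cite{Pu}. It was established in the plane in
\cite{AIM}, and recently in all dimensions by Chen, Trudinger, and Wang
\cite{CTW}, who also report independent proofs by others. Estimates on
$\bZ^d$ with exponent $d$ go back to \cite{La} and \cite{KT}. For nonlocal
operators, Guillen and Schwab \cite{GS} treated a special class of kernels
and asked which operators admit such estimates. Uniform ellipticity alone is
not enough, by \cite{JX}, where Kitano's improvements of \cite{GS} are also
described. For operators of variable order see \cite{Fo}. Our results apply
to every finitely generated cone of symmetric kernels, singular or not. The
case $k=2$ is special. There one has the $L_2$-method of Brezis and Evans
\cite{BE}, and for two L\'evy generators $p_\delta$ can be extracted from
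the multiplier bounds in \cite{BB07}.

In Section \ref{sec1} we replace finite chains by Riemann surfaces with
long necks, in the spirit of Colin de Verdi\`ere \cite{CdV}. A product of
such surfaces is a K\"ahler manifold, and the Aubin--Yau theorem takes the
place of the normal mapping. To reach $p_\delta$ we follow the scheme of
\cite{CTW}, with Demailly's holomorphic Morse inequalities instead of the
real ones. The function $Q$ used there and its algebra are due to
\cite{CTW}. Section \ref{sec2} passes to general generators and contains
\eqref{0.1}. Section \ref{sec3} is devoted to the maximum estimate and its
sharpness, and Section \ref{sec4} to occupation times. We do not consider
boundary weights, the endpoint $p=p_\delta$, or pointwise bounds for
$\delta=0$.

Throughout, $k\ge2$. For $y\in\bR^k$ and $0\le\delta<1/k$ put
$$
\bar y=\frac1k\sum_iy_i,\qquad
\Delta_\delta=\Big\{a\in\bR^k:\ a_i\ge\delta,\ \sum_ia_i=1\Big\},
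$$
$$
F_\delta(y)=\min_{a\in\Delta_\delta}a\cdot y
=\delta\sum_iy_i+(1-k\delta)\min_iy_i .
$$
We write $\one=(1,\dots,1)$ and $\bL u=(L_1u,\dots,L_ku)$. A scalar added
to a vector is added to each entry. By $\sigma_l$ we denote the elementary
symmetric functions, and by $\Gamma_j$ the cone where
$\sigma_1,\dots,\sigma_j>0$. Constants denoted by $N$ may change from line
to line.

\section{Products of finite chains}\label{sec1}

Let $L_i$ generate a Markov chain on a finite set $S_i$ with a strictly
positive invariant probability measure $m_i$. Let $L_2,\dots,L_k$ be
reversible. Set $S=\prod S_i$ and $m=\bigotimes m_i$, and let $L_i$ act in
the $i$th variable.

\begin{theorem}\label{thm1}
(a) For any $\varphi:S\to\bR$,
$$
\int_S\prod_{i=1}^k(1+L_i\varphi)_+\,dm\ge1 .
$$

(b) Let $L_1$ be reversible as well, let $0<\delta<1/k$, and let
$q\in(p_\delta,k)$ not be an integer. There is $N_0=N_0(k,\delta,q)\ge1$
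such that, for any $\varphi$,
\begin{equation}\label{1.1}
\int_SG(1+\bL\varphi)\,dm\ge1,\qquad
G(y):=\min\big(N_0F_\delta(y)_+^q,\ \bar y_+^{\,q}\big).
\end{equation}
\end{theorem}

The proof uses four lemmas. On a Riemann surface we normalize $dd^c$ so
that, in conformal coordinates, $dd^ch$ is the Laplacian of $h$ times the
area form.

\begin{lemma}\label{surface}
Let $V$ be a finite set with at least two points, and let
$c(x,y)=c(y,x)>0$ for $x\ne y$. For each $R\ge1$ there exist a compact
connected Riemann surface $\Sigma$, smooth nonnegative $2$-forms $\pi_x$
with integral one and disjoint supports, and smooth functions $h_x$,
$x\in V$, such that
$$
R\,dd^ch_x=\sum_{y\ne x}c(x,y)(\pi_y-\pi_x),\qquad
|h_x-\delta_{xy}|\le N/R\quad\text{on }\operatorname{supp}\pi_y ,
$$
with $N$ independent of $R$.
\end{lemma}

\begin{proof}
Let $P_x$ be a sphere with one small disc removed for each $y\neq x$. Give
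the boundary circles disjoint collars conformal to $[-1,0]\times\bR/\bZ$.
Fix $\pi_x$ supported in $P_x$ away from the collars. Join $P_x$ to $P_y$
by the flat cylinder $[0,\ell]\times\bR/\bZ$ with $\ell=R/c(x,y)$. This
defines $\Sigma$.

Fix a smooth $\chi$ with $\chi(s)=0$ for $s\le-1/2$ and $\chi(s)=s$ for
$s\ge-1/4$. On the tube $-1\le s\le\ell+1$ leading from $P_x$ to $P_y$ put
$$
h^0_x=1-\chi(s)/\ell\quad(s\le\ell/2),\qquad
h^0_x=\chi(\ell-s)/\ell\quad(s\ge\ell/2).
$$
Let $h_x^0=1$ on the rest of $P_x$ and $h^0_x=0$ elsewhere. Then $h_x^0$ is
smooth and
$$
R\,dd^ch_x^0=\sum_{y\ne x}c(x,y)(\beta_{yx}-\beta_{xy}).
$$
Here $\beta_{xy}$ is $\chi''$ times the area form on the collar of $P_x$
facing $P_y$. It has integral one and does not depend on $R$.

Solve $dd^cg_{xy}=\pi_x-\beta_{xy}$ on $\Sigma$, with $g_{xy}$ of mean zero
on $P_x$ for a fixed metric on $P_x$. The Dirichlet integral of $g_{xy}$
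over $\Sigma$ is at most $N\|g_{xy}\|_{L_2(P_x)}$. By Poincar\'e's
inequality on $P_x$, this norm is therefore bounded uniformly in $R$.
Interior estimates bound $g_{xy}$ near the support of $\pi_x-\beta_{xy}$,
and the maximum principle extends the bound to $\Sigma$. It remains to set
$h_x=h_x^0+R^{-1}\sum_yc(x,y)(g_{yx}-g_{xy})$.
\end{proof}

Now let $X$ be a product of $n$ compact Riemann surfaces with positive area
forms $\omega_i$ of integral one. Then $\omega=\sum\omega_i$ is a K\"ahler
form and $dV=\omega^n/n!$ is a probability measure. Let $\cD$ be any fixed
positive multiple of $dd^c$. For a function $\Phi$ on $X$ let $H(\Phi)$ be
the Hermitian matrix of $\omega+\cD\Phi$ in an $\omega$-orthonormal frame
adapted to the product. Let $y(\Phi)$ be its diagonal.

\begin{lemma}\label{aubin}
For any smooth functions $\Phi_t$, $t\in S_1$, on $X$, with $L_1$ acting
in $t$,
$$
\sum_tm_1(t)\int_X(1+L_1\Phi_t)_+\prod_iy_i(\Phi_t)_+\,dV\ge1 .
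$$
\end{lemma}

\begin{proof}
We use the penalization of Berman \cite{Be}. Take smooth
$g_t>\prod_iy_i(\Phi_t)_+$ and $\beta>0$. By the Aubin--Yau theorem
\cite{Au}, \cite{Ya} there are smooth $\psi_t$ with
$$
H(\psi_t)>0,\qquad \varrho_t:=\det H(\psi_t)=e^{\beta(\psi_t-\Phi_t)}g_t .
$$
By Stokes' theorem, $\int\varrho_t\,dV=1$. At a maximum point of
$\psi_t-\Phi_t$ we have $0<H(\psi_t)\le H(\Phi_t)$, so that $\varrho_t<g_t$
there by Hadamard's inequality. Hence $\psi_t\le\Phi_t$ and
$\varrho_t\le g_t$ everywhere. Since $re^{-\beta r}\le1/\beta$, also
$$
\int_X(\Phi_t-\psi_t)\varrho_t\,dV\le\beta^{-1}\int_Xg_t\,dV .
$$

The Aubin--Mabuchi energy $\cE$ is a concave functional on
$\{\psi:H(\psi)>0\}$ whose differential at $\psi$ is $\det H(\psi)\,dV$
(see \cite{BB10}). Therefore
$$
\cE(\psi_s)-\cE(\psi_t)\le\int_X(\psi_s-\psi_t)\varrho_t\,dV
\le\int_X(\Phi_s-\Phi_t)\varrho_t\,dV+N/\beta .
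$$
Multiply this by $m_1(t)$ and by the jump rate from $t$ to $s$, and sum. The
left-hand sides add up to zero because $m_1$ is invariant. Thus
$$
1-N/\beta\le\sum_tm_1(t)\int_X(1+L_1\Phi_t)\varrho_t\,dV
\le\sum_tm_1(t)\int_X(1+L_1\Phi_t)_+g_t\,dV .
$$
Let $\beta\to\infty$, and then let $g_t\to\prod_iy_i(\Phi_t)_+$ uniformly.
\end{proof}

For assertion (b) put $j=\lfloor q\rfloor$, so that $1\le j\le k-1$. Lists
of real numbers are arranged in decreasing order. Recall that $r_j>0$ for
$r\in\Gamma_j$. For a list $r$, a noninteger $s$, and $b>0$ set
$$
I_s(r,b)=\sum_{l\ge0}\frac{(-1)^l\sigma_l(r)\,b^{s-l}}{s-l}.
$$
For $y\in\bar\Gamma_j\subset\bR^k$ let $Q(y)=(-1)^jI_q(y,y_j)$ if $y_j>0$,
and $Q(y)=0$ otherwise. For $y\in\bR^k$ let $\Pi(y)=\prod y_i$ if at most
$j-1$ entries are negative, and $\Pi(y)=0$ otherwise. We take three
algebraic facts from \cite{CTW}: Proposition 3.2 with its proof,
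Proposition 4.2, and Lemma 4.3.

\smallskip
(Q1) $Q$ is continuous and $q$-homogeneous on $\bar\Gamma_j$, and
$$
Q(y)=(-1)^{j-1}\int_0^\infty
\Big[\Pi(t-y)-\sum_{l=0}^j(-1)^l\sigma_l(y)t^{k-l}\Big]t^{q-k-1}\,dt .
$$
The integral of the absolute value of the integrand is at most $N|y|^q$.

(Q2) $Q\le N\sigma_j^{q/j}$ on $\bar\Gamma_j$.

(Q3) Let $r\in\Gamma_l$ be a list of any length $\ge l\ge1$, let $l-1<s<l$,
$b>0$, and $r_{l+1}\le b\le r_{l-1}$. A condition whose index is out of
range is omitted. Then $(-1)^{l+1}I_s(r,b)>0$.
\smallskip

The next argument follows the one outlined in \cite{CTW}. We write it out
because we also need $q\le k/2$, as well as the exact constant in front of
$\bar y^{\,q}$.

\begin{lemma}\label{algebra}
We have $Q(\one)>0$ and, if $N_0(k,\delta,q)$ is large enough,
$Q\le Q(\one)G$ on $\bar\Gamma_j$.
\end{lemma}

\begin{proof}
Let $z\in\Gamma_j$ have length $n\ge j$. Put $b=z_j$,
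$A=(-1)^jI_q(z,b)$, and $B=(-1)^{j+1}I_{q-1}(z,b)$. Then $B>0$ by (Q3). We
claim that
\begin{equation}\label{1.2}
D:=(n+1-q)\sigma_1(z)B-qnA\ge0 .
\end{equation}
Denote by $z^{ii'}$ the list $z$ with two entries deleted, and set
$$
c_l:=(n-l-1)\sigma_1(z)\sigma_{l+1}(z)-(l+2)n\sigma_{l+2}(z)
=\sum_{i<i'}(z_i-z_{i'})^2\sigma_l(z^{ii'}).
$$
In the coefficient of $b^{q-2-l}$ in $D$ write $q=(l+2)+(q-2-l)$, and use
$\sum_l(-1)^l\sigma_l(z)b^{-l}=0$. This gives
$$
D=(-1)^j\sum_{l\ge0}\frac{(-1)^lc_l\,b^{q-2-l}}{q-2-l}.
$$
If all $z_i$ coincide, then $D=0$. In particular $Q(\one)>0$.

Otherwise let $r$ be the list of eigenvalues of the compression of
$\operatorname{diag}z$ to the orthogonal complement of $(1,\dots,1)$ and
$z$. The Cauchy--Binet formula gives $c_l=c_0\sigma_l(r)$, whence
$D=c_0(-1)^jI_{q-2}(r,b)$. By interlacing, $z_{i+2}\le r_i\le z_i$. If $j=1$,
then
$$
-I_{q-2}(r,b)=\int_b^\infty t^{q-3}\prod_i(1-r_i/t)\,dt>0 .
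$$
If $j\ge2$, Newton's inequalities and $z\in\Gamma_j$ give $c_l\ge0$ for
$l\le j-1$. Append a zero to $r$, which does not change $I_{q-2}$, and add
$\eta>0$ to all entries and to $b$. The new list is in $\Gamma_{j-1}$. At
least $j-2$ of its entries are $\ge b+\eta$, and at most $j-1$ are
$>b+\eta$. So (Q3) applies with $l=j-1$, and $\eta\downarrow0$ yields
\eqref{1.2}.

For $y\in\Gamma_j\subset\bR^k$, termwise differentiation gives
$(d/ds)Q(y+s)=(k+1-q)B$, where $B$ corresponds to $z=y+s$. By \eqref{1.2},
the ratio $Q(y+s)/(\bar y+s)^q$ is nondecreasing in $s\ge0$. Letting
$s\to\infty$ we obtain $Q(y)\le Q(\one)\bar y^{\,q}$, and this extends to
$\bar\Gamma_j$ by continuity.

Finally, let $0\ne y\in\bar\Gamma_j$ and $F_\delta(y)\le0$. Then $y_k<0$.
The list $z=(y_1,\dots,y_{k-1})$ is in $\Gamma_j$, because
$\sigma_l(z)=\sigma_l(y)-y_k\sigma_{l-1}(z)$. The condition
$F_\delta(y)\le0$ means that
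$y_k\le-\sigma_1(z)(k-p_\delta)/(p_\delta(k-1))$. By \eqref{1.2} with
$n=k-1$,
$$
Q(y)=A+y_kB\le\frac{\sigma_1(z)B}{k-1}
\Big(\frac{k-q}{q}-\frac{k-p_\delta}{p_\delta}\Big)<0 .
$$
Thus $F_\delta>0$ on the compact set
$\{y\in\bar\Gamma_j:|y|=1,\ Q(y)\ge0\}$. By homogeneity,
$Q\le N(F_\delta)_+^q$ on $\bar\Gamma_j$.
\end{proof}

\begin{lemma}\label{morse}
Let $n=k$. For any smooth $\Phi$ on $X$ we have
$\int_XG(y(\Phi))\,dV\ge1$.
\end{lemma}

\begin{proof}
Write $e(u)$ for the list of eigenvalues of $H(u)$. Demailly's inequalities
\cite{De} state that, if $\alpha$ is the Chern form of a Hermitian
holomorphic line bundle $E$, then, as $\ell\to\infty$,
$$
\sum_{s=0}^r(-1)^{r-s}\dim H^s(X,E^{\otimes\ell})
\le(-1)^r\frac{\ell^k}{k!}\int_{X_r}\alpha^k+o(\ell^k).
$$
Here $X_r$ is the set where $\alpha$ is nondegenerate and has at most $r$
negative eigenvalues.

Let $u$ be smooth and $t\ne1$ rational. Take $r=j-1$, and let $\alpha$ be a
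positive integer multiple of $(t-1)\omega-\cD u$ with integral class. For
$t>1$ the bundle is ample, so only $H^0$ contributes, and its dimension is
given by the Riemann--Roch theorem. For $t<1$ the left-hand side is zero by
Kodaira's vanishing theorem. In both cases
\begin{equation}\label{1.3}
(-1)^{j-1}\Big[\int_X\Pi(t-e(u))\,dV-\Pi(t-\one)\Big]\ge0 .
\end{equation}
By Stokes' theorem, $\int\sigma_l(e(u))\,dV=\sigma_l(\one)$. Since $\Pi$ is
continuous, these relations extend to all $t$ and all $u\in C^{1,1}(X)$.

Now let $u$ be the supremum of the $(\omega,j)$-subharmonic functions not
exceeding $\Phi$. By the theorem of Chu and McCleerey \cite{CM},
$u\in C^{1,1}(X)$. Moreover, $e(u)\in\bar\Gamma_j$ a.e., and
$\sigma_j(e(u))=0$ a.e.\ on $\{u<\Phi\}$ (see \cite{LN}). From (Q1) and
\eqref{1.3} we get
$$
\int_XQ(e(u))\,dV\ge Q(\one).
$$
On $\{u<\Phi\}$ the integrand is nonpositive by (Q2). Almost everywhere on
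$\{u=\Phi\}$ we have $H(u)=H(\Phi)$. There
$$
Q(e(u))\le Q(\one)G(e(\Phi))\le Q(\one)G(y(\Phi))
$$
by Lemma \ref{algebra}, since the eigenvalues and the diagonal have the
same sum and $\min e_i\le\min y_i$. The assertion follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.}
A reversible generator has the form
$$
L_i\varphi(x)=m_i(x)^{-1}\sum_yc_i(x,y)(\varphi(y)-\varphi(x))
$$
with symmetric $c_i$. By duplicating a state and by continuity, we may
assume that $|S_i|\ge2$ and $c_i>0$. Take $\Sigma_i$, $\pi_{x_i}$, and
$h_{x_i}$ from Lemma \ref{surface}, and put $\cD=R\,dd^c$. Fix positive
area forms $\pi_i^*$ of integral one, and for $0<\eta<1/2$ let
$$
\omega_i=(1-\eta)\sum_{x_i}m_i(x_i)\pi_{x_i}+\eta\pi_i^* .
$$

For (b) let $X=\prod_{i=1}^k\Sigma_i$ and
$\Phi(z)=\sum_x\varphi(x)\prod_ih_{x_i}(z_i)$. By the symmetry of $c_i$,
$$
y_i(\Phi)(z)=1+\sum_xL_i\varphi(x)\,
\frac{m_i(x_i)\pi_{x_i}}{\omega_i}(z_i)\prod_{l\ne i}h_{x_l}(z_l).
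$$
These functions are bounded uniformly in $\eta$. As $\eta\downarrow0$, the
measure $dV$ tends in variation to $\sum_xm(x)\bigotimes_i\pi_{x_i}$. On the
set where all $\pi_{x_i}(z_i)>0$, the limit of $y_i(\Phi)$ is
$1+L_i\varphi(x)+O(1/R)$. Apply Lemma \ref{morse}, let $\eta\downarrow0$,
and then let $R\to\infty$. This gives \eqref{1.1}.

For (a) perform the same construction in $x_2,\dots,x_k$ for each value
$t$ of $x_1$. On the corresponding sets also
$L_1\Phi_t=L_1\varphi+O(1/R)$, and Lemma \ref{aubin} gives the result. \qed

\section{General generators: integral estimates}\label{sec2}

From now on $P^1_t,\dots,P^k_t$ are Markov semigroups on a space $(S,m)$,
with generators $L_i$, of one of the following two types.

\smallskip
(P) $(S,m)$ is a product of $\sigma$-finite standard Borel spaces
$(S_i,m_i)$. The semigroup $P^i_t$ acts in $x_i$ by a measurable transition
probability function which leaves $m_i$ invariant, and it is strongly
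continuous in $L_p$ for $1\le p<\infty$.

(C) $S=\bR^d$, $m$ is Lebesgue measure, and each $P^i_t$ is the semigroup
of a L\'evy process.
\smallskip

We always assume that $P^2_t,\dots,P^k_t$ are symmetric. Introduce
$$
J_i=\int_0^\infty e^{-r}P^i_{\varepsilon r}\,dr,\qquad
L_i^\varepsilon=\varepsilon^{-1}(J_i-I)=L_iJ_i .
$$
Let $\cW_p$ be the set of $u\in L_p+L_\infty$ such that $u_+\in L_p$ and,
for each $i$ and $s>0$, $L_i^\varepsilon u$ converges in $L_p(\{u>s\})$ as
$\varepsilon\downarrow0$. The limits define $L_iu$ on $\{u>0\}$, and norms
of expressions involving $L_iu$ are taken over this set.

The class $\cW_p$ contains the common domain of the $L_i$ in $L_p$. In case
(C) it also contains every $u\in C_b(\bR^d)\cap W^2_{p,\rm loc}(\Omega)$
with $u\le0$ outside a bounded open set $\Omega$. Indeed, take
$\chi\in C_0^\infty(\Omega)$ equal to one near $\{u\ge s\}$. Then
$\chi u\in W^2_p$ is in the domain of $L_i$. On $\{u>s\}$ the functions
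$L_i^\varepsilon((1-\chi)u)$ converge boundedly to the integral of
$(1-\chi)u$ against the L\'evy measure (see \cite[Corollary 8.9]{Sa}).

\begin{theorem}\label{thm2}
Let $\lambda>0$, $p<\infty$, and $u\in\cW_p$.

(a) Let $p\ge k$ and $g=\prod_i(\lambda u-L_iu)_+^{1/k}$. Then
$$
(\lambda s)^km(u>s)\le\int_{u>s}g^k\,dm,\qquad s>0 .
$$
If $p>k$, then $\lambda\|u_+\|_p\le(p/(p-k))^{1/k}\|g\|_p$.

(b) Let $P^1_t$ be symmetric, $0<\delta<1/k$, and $p>p_\delta$. For any
measurable $a:S\to\Delta_\delta$ and $L=\sum a_iL_i$,
$$
\lambda\|u_+\|_p\le N(k,\delta,p)\|(\lambda u-Lu)_+\|_p .
$$
\end{theorem}

\begin{remark}
If $a(x)\in\Delta_0$ and $\lambda u-Lu\le k(a_1\cdots a_k)^{1/k}f$ with
$f\ge0$, then $g\le f$ by the inequality between the means. Thus
$a_1\cdots a_k$ plays the part of $\det a$. Two nonsymmetric generators
cannot be allowed: for $L_1=-L_2=d/dx$ and $u=e^{-\lambda|x|}$ on $\bR$ we
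have $g=0$.
\end{remark}

We treat the two assertions together. In case (a) put $q=k$,
$G(y)=\prod(y_i)_+$, and $\delta_*=0$. In case (b) take a noninteger
$q\in(p_\delta,\min(p,k))$, take $G$ from \eqref{1.1}, and put
$\delta_*=\delta$. In both cases $G$ is nonnegative, nondecreasing, locally
Lipschitz, and $q$-homogeneous, and
\begin{equation}\label{2.1}
G(\one)=1,\qquad G(y)\le\bar y_+^{\,q},\qquad
G(y)=0\ \text{ if }F_{\delta_*}(y)\le0 .
\end{equation}

\begin{lemma}\label{transfer}
If $b,\varepsilon>0$ and $w\ge0$ is integrable and belongs to $L_q$, then
\begin{equation}\label{2.2}
\int_S\big[G(b-\bL^\varepsilon w)-b^q\big]\,dm\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|G(b-y)-G(b-y')|\le N(1+|y|+|y'|)^{q-1}|y-y'|$. Hence the integral
is a continuous function of $\bL^\varepsilon w$ in the norm
$\|\cdot\|_1+\|\cdot\|_q$.

In case (P), take finite families of disjoint subsets of $S_i$ of finite
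positive measure. Let $E$ be the operator which averages over the product
cells and gives zero outside them. Along a suitable sequence of such
families $E\to I$ strongly in the above norm. So it suffices to prove
\eqref{2.2} with $Ew$ and $EJ_iE$ in place of $w$ and $J_i$.

Regard the cells in $S_i$ as states, and add a state $\partial$ of mass one.
Define
$$
c(A,B)=\int_AJ_iI_B\,dm_i,
$$
$$
c(A,\partial)=m_i(A)-\sum_Bc(A,B),\qquad
c(\partial,B)=m_i(B)-\sum_Ac(A,B).
$$
The rates $c(A,B)/(\varepsilon m_i(A))$ define a finite chain with
invariant measure $m_i$, reversible if $J_i$ is symmetric. Extend $Ew$ by
zero to the points with a coordinate $\partial$. Normalize the measures and
apply Theorem \ref{thm1} to $-Ew/b$. At the added points the integrand in
\eqref{2.2} is nonpositive, so these points can be dropped.

In case (C), by continuity we may assume that $w$ and the convolution
kernels of the $J_i$ have compact supports. Then $\bR^d$ can be replaced by
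a large torus $\mathbb T$. Apply the preceding argument to
$w(x_1+\dots+x_k)$ on $\mathbb T^k$. The sum maps Haar measure to Haar
measure, and \eqref{2.2} follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}.}
Take $w=(u-s)_+$ in \eqref{2.2}. The integrand is nonpositive where $w=0$,
and $L_i^\varepsilon w\ge L_i^\varepsilon u$ on $\{u>s\}$. Hence
\begin{equation}\label{2.3}
b^qm(u>s)\le\int_{u>s}G(b-\bL^\varepsilon w)\,dm
\le\int_{u>s}G(b-\bL^\varepsilon u)\,dm .
\end{equation}
Put $b=\lambda s$ and let $\varepsilon\downarrow0$. With
$g=G(\lambda u-\bL u)^{1/q}$ we get
$(\lambda s)^qm(u>s)\le\int_{u>s}g^q\,dm$. If $p>q$, multiply by
$ps^{p-q-1}$ and integrate in $s$. This gives
$$
\lambda^q\|u_+\|_p^p\le\frac p{p-q}\int_{u>0}g^qu^{p-q}\,dm
\le\frac p{p-q}\|g\|_p^q\|u_+\|_p^{p-q}.
$$
Assertion (a) follows. In case (b) it remains to note that
$g\le N_0^{1/q}(\lambda u-Lu)_+$. \qed

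\section{Estimates of the maximum}\label{sec3}

Set $A^i_t=t^{-1}\int_t^{2t}P^i_s\,ds$. Here we assume that, for some
$\kappa,\nu>0$ and $T\in(0,\infty]$,
\begin{equation}\label{3.1}
\|A^1_t\cdots A^k_tf\|_\infty\le\kappa t^{-\nu}\|f\|_1
\qquad\text{for finite }t\in(0,T].
\end{equation}

\begin{theorem}\label{thm3}
Let $0<\delta<1/k$ and $\nu<p<\infty$. Suppose that either $p\ge k$, or
$P^1_t$ is symmetric and $p>p_\delta$. Let $a:S\to\Delta_\delta$ be
measurable, $L=\sum a_iL_i$, and $u\in\cW_p$. Then, for any $\lambda>0$ with
$\lambda\ge1/T$,
\begin{equation}\label{3.2}
u\le N\lambda^{\nu/p-1}\|(\lambda u-Lu)_+\|_p\quad\text{a.e.}
\end{equation}
If $T=\infty$ and $u\le0$ outside a set $\Omega$ of finite measure, then
\begin{equation}\label{3.3}
u\le Nm(\Omega)^{1/\nu-1/p}\|(Lu)_-\|_p\quad\text{a.e.}
\end{equation}
The constants depend only on $k,\delta,p,\nu$, and $\kappa$.
\end{theorem}

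\begin{remark}\label{examples}
In case (P), condition \eqref{3.1} holds with $\nu=\sum\nu_i$ if the $i$th
heat kernel is at most $Nt^{-\nu_i}$. This covers products of graphs,
manifolds, and fractals. For instance, balanced nearest neighbor walks on
$\bZ^k$ satisfy \eqref{3.3} in Pucci's range $p>\max(k/2,p_\delta)$.

In case (C), suppose that the $L_i$ are symmetric and the symbol of
$-\sum L_i$ is at least $c|\xi|^\alpha$. Then Fourier inversion gives
\eqref{3.1} with $\nu=d/\alpha$ and $T=\infty$.

Adjoining $\partial_t$ as the nonsymmetric generator increases both $k$
and $\nu$ by one and yields parabolic estimates. For
$\partial_t,D_{11},\dots,D_{dd}$ the exponent is Krylov's $d+1$.
\end{remark}

\begin{corollary}\label{values}
Let a measurable matrix function $(a^{il}(x))$ take values in the convex
hull of $k$ symmetric $d\times d$ matrices with eigenvalues in
$[\eta,\eta^{-1}]$. Let $\Omega\subset\bR^d$ be bounded and open, $p\ge k$,
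$d/2<p<\infty$, and $u\in W^2_{p,\rm loc}(\Omega)\cap C(\bar\Omega)$. Then
$$
\sup_\Omega u\le\sup_{\partial\Omega}u
+N(d,k,\eta,p)|\Omega|^{2/d-1/p}\|(a^{il}D_{il}u)_-\|_{L_p(\Omega)} .
$$
\end{corollary}

Indeed, call the matrices $M_i$ and put $\delta=\eta^2/(2k)$. The matrices
$$
B_i=(1-k\delta)^{-1}\Big(M_i-\delta\sum_lM_l\Big)
$$
satisfy $B_i\ge(\eta/2)I$. For $c\in\Delta_0$ we have
$\sum c_iM_i=\sum(\delta+(1-k\delta)c_i)B_i$. So \eqref{3.3} applies with
$\nu=d/2$ to $u-\sup_{\partial\Omega}u$, extended outside $\Omega$ as a
bounded continuous nonpositive function.

\begin{remark}
The thresholds are sharp for every $d\ge k$. Take $L_i=D_{ii}$ for $i<k$ and
$L_k=\sum_{l\ge k}D_{ll}$. The Laplacian shows that $\nu=d/2$ cannot be
decreased. Now let $1\le p<p_\delta$, and define $\alpha>0$ by
$p_\delta=k/(1+\alpha)$. Then $F_\delta(1,\dots,1,-\alpha)=0$. We use a
staircase laminate, as is done in \cite{CTW}.

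Start with a quadratic $u$ which is positive in an ellipsoid $\Omega$,
vanishes on $\partial\Omega$, and has $y:=-\bL u=\one$. On an open set where
$y$ is constant we may add $\ell^{-2}\chi(x)h(\ell x_i)$ to $u$. Here $h$ is
periodic, $h''$ takes two values, $\chi$ is a cut-off function, and $\ell$
is large. This splits $y_i$ into two prescribed values with the same mean,
and changes $u$ as little as we wish. There is an exceptional set of
arbitrarily small measure, on which $y$ stays bounded.

Fix $\beta>1$. Starting from $y=t\one$, split $y_i=t$ into $\beta t$ and
$-\alpha\beta t$ for $i=1,\dots,k$ in turn, each time continuing only with
the first value. On the abandoned sets $F_\delta(y)\le0$. After $n$ such
rounds, up to an arbitrarily small error,
$$
\int_\Omega F_\delta(y)_+^p\,dx\le|\Omega|
\Big[\beta^p\Big(\frac{1+\alpha\beta}{(1+\alpha)\beta}\Big)^k\Big]^n .
$$
For $\beta$ close to $1$ the bracket is less than one, since
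$p<k/(1+\alpha)$. Let $a(x)$ be a vertex of $\Delta_\delta$ with
$a\cdot y=F_\delta(y)$. Then $\|(Lu)_-\|_p\to0$ as $n\to\infty$, while
$\sup u$ stays away from zero. So \eqref{3.3} fails. The coefficient matrix
takes only $k$ values, and $p_\delta\to k$ as $\delta\downarrow0$. Hence no
$p<k$ can serve for all $\eta$ in Corollary \ref{values}.
\end{remark}

We prepare the proof of the theorem with two lemmas. We use $G$, $q$, and
$\delta_*$ from case (a) of Section \ref{sec2} if $p\ge k$, and from case
(b) otherwise. Then $q\le p$ and $G\le N_0(F_\delta)_+^q$, where
$N_0=\delta^{-k}$ in case (a).

\begin{lemma}\label{sobolev}
Let $0\le w\in L_q$, $m(w>0)<\infty$, and $b,\varepsilon>0$. Put
$$
M=b^{1-q}\int_{w>0}G(b-\bL^\varepsilon w)\,dm .
$$
If $0<t\le T$ and $4\kappa M\le bt^\nu$, then
$\|w\|_1\le N(k,\delta)M(\varepsilon+t)$.
\end{lemma}

\begin{proof}
By truncation it suffices to consider bounded $w$, assuming only
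$2\kappa M\le bt^\nu$. Define $v_0=w$ and
$$
v_{n+1}=\max\Big(w,\ \max_{a\in\Delta_{\delta_*}}\sum_ia_iJ_iv_n
-\varepsilon b\Big).
$$
These functions are integrable, and they increase to a limit
$v\le\|w\|_\infty$. Where $v_n>w$ we have
$F_{\delta_*}(b-\bL^\varepsilon v_n)\le0$, so that
$G(b-\bL^\varepsilon v_n)=0$. Where $v_n=w$ we have
$L_i^\varepsilon v_n\ge L_i^\varepsilon w$. Therefore \eqref{2.2} gives
\begin{equation}\label{3.4}
b^qm(v_n>0)+\int_{v_n=0}\big[b^q-G(b-\bL^\varepsilon v_n)\big]\,dm
\le b^{q-1}M ,
\end{equation}
and the last integrand is nonnegative. It follows that $m(v>0)\le M/b$. So
$v$ is integrable, and the same argument gives \eqref{3.4} for $v$.

Put $y=b-\bL^\varepsilon v$. Then $\bar y\ge F_{\delta_*}(y)\ge0$
everywhere. On $\{v=0\}$ all $y_i\le b$, so that $G(y)\le b^{q-1}\bar y$ by
\eqref{2.1}. Since $\int L_i^\varepsilon v\,dm=0$, inequality \eqref{3.4}
yields
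$$
\int_{v>0}\bar y\,dm=b\,m(v>0)+\int_{v=0}(b-\bar y)\,dm\le M .
$$
On $\{v=0\}$ we have $L_i^\varepsilon v\le k(b-\bar y)$. On $\{v>0\}$ we
have $L_i^\varepsilon v\le b+N\bar y$, because $F_{\delta_*}(y)\ge0$. Hence
$$
\|L_i^\varepsilon v\|_1=2\|(L_i^\varepsilon v)_+\|_1\le NM .
$$

Next,
$$
v-A^i_tJ_iv=-\Big(\varepsilon+\frac1t\int_t^{2t}\!\!\int_0^sP^i_r\,dr\,ds
\Big)L_i^\varepsilon v .
$$
All these operators commute. With $B=\prod_iA^i_tJ_i$, a telescoping sum
gives $\|v-Bv\|_1\le NM(\varepsilon+t)$. By \eqref{3.1},
$$
\|v\|_1\le\|v-Bv\|_1+\int_{v>0}Bv\,dm
\le NM(\varepsilon+t)+\kappa t^{-\nu}(M/b)\|v\|_1 .
$$
The last term is at most $\|v\|_1/2$, and $w\le v$.
\end{proof}

\begin{lemma}\label{iteration}
Let $u\in L_p+L_\infty$, $u_+\in L_p$, $\lambda\ge1/T$, and
$\lambda,K,\varepsilon>0$. Put $\Lambda=K\lambda^{\nu/p-1}$ and
$f=F_\delta(\lambda u-\bL^\varepsilon u)_+$. If
$\|f\|_{L_p(\{u>\Lambda\})}\le K$, then
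$$
m\big(u>N\Lambda(1+\varepsilon\lambda2^{n/p})\big)\le N2^{-n}\lambda^{-\nu},
\qquad n=0,1,\dots
$$
\end{lemma}

\begin{proof}
We use De Giorgi's iteration. Let $s\ge\Lambda$ and $\mu(s)=m(u>s)$. On
$\{u>s\}$,
$$
G(b-\bL^\varepsilon u)\le N_0(b+f-\lambda s)_+^q .
$$
Inequality \eqref{2.3} with $b=\lambda s$ and H\"older's inequality give
\begin{equation}\label{3.5}
\mu(s)\le N\big(K/(\lambda s)\big)^p .
\end{equation}

Suppose that $\mu(s)\le\mu$ for some $\mu>0$. Take $w=(u-s)_+$ and
$b=K\mu^{-1/p}$. Then $M\le2^qN_0b\mu$ in Lemma \ref{sobolev}. Put
$t(\mu)=(2^{q+2}N_0\kappa\mu)^{1/\nu}$. If $t(\mu)\le T$, we obtain, for
any $h>0$,
$$
h\mu(s+h)\le\|w\|_1\le N_1K\mu^{1-1/p}(\varepsilon+t(\mu)).
$$
Thus $\mu(s+h)\le\mu/2$ for $h=2N_1K\mu^{-1/p}(\varepsilon+t(\mu))$.

Define $\mu_0$ by $t(\mu_0)=1/\lambda$. By \eqref{3.5} we have
$\mu(s_0)\le\mu_0$ for some $s_0=N\Lambda\ge\Lambda$. Apply the previous
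step successively with $\mu=2^{-l}\mu_0$, $l=0,\dots,n-1$. The increments of
the level are
$$
h_l=N\Lambda\big(2^{-l(1/\nu-1/p)}+\varepsilon\lambda2^{l/p}\big).
$$
Since $p>\nu$, their sum is at most
$N\Lambda(1+\varepsilon\lambda2^{n/p})$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm3}.}
Take any $K>\|(\lambda u-Lu)_+\|_p$. Since
$F_\delta(\lambda u-\bL u)\le\lambda u-Lu$, the assumption of Lemma
\ref{iteration} holds for small $\varepsilon$. Let
$\varepsilon\downarrow0$, and then $n\to\infty$. This gives \eqref{3.2}.

To prove \eqref{3.3} we may assume that $(Lu)_-\in L_p$. Then $u_+$ is
bounded by \eqref{3.2}, and
$$
\|u_+\|_\infty\le N\lambda^{\nu/p-1}\|(Lu)_-\|_p
+N\lambda^{\nu/p}m(\Omega)^{1/p}\|u_+\|_\infty .
$$
Choose $\lambda$ so that the coefficient of $\|u_+\|_\infty$ on the right is
$1/2$. \qed

\section{Estimates for occupation times}\label{sec4}

Consider case (C). On a filtered probability space satisfying the usual
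conditions, let $a_t$ be a progressively measurable $\Delta_0$-valued
process. Let $x_t$ be an adapted c\`adl\`ag process in $\bR^d$ such that
$$
\phi(x_t)-\int_0^ta_s\cdot\bL\phi(x_s)\,ds
$$
is a martingale for every $\phi\in C_b^\infty(\bR^d)$. Thus $x_t$ is driven
by $k$ L\'evy processes whose speeds may depend on the whole past. Put
$\theta(a)=k(a_1\cdots a_k)^{1/k}$.

\begin{theorem}\label{thm4}
Let $f\ge0$ be a Borel function and $\lambda>0$.

(a) If $k<p<\infty$ and $x_0$ has a density $\varrho$, then
$$
E\int_0^\infty e^{-\lambda t}\theta(a_t)f(x_t)\,dt
\le\frac1\lambda\Big(\frac p{p-k}\Big)^{1/k}
\|\varrho\|_{p/(p-1)}\|f\|_p .
$$

(b) Let \eqref{3.1} hold, let $\delta$, $p$, and $\lambda$ be as in Theorem
\ref{thm3}, and let $a_t\in\Delta_\delta$. Then, for any initial
distribution,
\begin{equation}\label{4.1}
E\int_0^\infty e^{-\lambda t}f(x_t)\,dt\le N\lambda^{\nu/p-1}\|f\|_p .
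\end{equation}
If $T=\infty$ and $\tau$ is the exit time from an open set $\Omega$ of
finite measure, then
\begin{equation}\label{4.2}
E\int_0^\tau f(x_t)\,dt\le N|\Omega|^{1/\nu-1/p}\|f\|_p .
\end{equation}
\end{theorem}

There is also a stationary version, in which the exponent $k$ is attained
with constant one.

\begin{theorem}\label{thm5}
In the setting of Section \ref{sec1} let the chains be irreducible. Let
$a:S\to\Delta_0$, let $\pi$ be a stationary distribution of
$\sum a_i(x)L_i$, and let $f\ge0$. Then
$$
\int_S\theta(a)f\,d\pi\le\|f\|_{L_k(m)} .
$$
If $L_1$ is reversible, $a\in\Delta_\delta$ with $\delta>0$, and
$p>p_\delta$, then
$$
\int_Sf\,d\pi\le N(k,\delta,p)\|f\|_{L_p(m)} .
$$
\end{theorem}

\begin{remark}
Let $W_i>0$ be independent of $x_i$, with $\int W_i\,dm=1$. Then
$\pi=k^{-1}(\sum W_i)m$ is stationary for $a_i=W_i/\sum_lW_l$. In this
special case Theorem \ref{thm5} is the Loomis--Whitney inequality
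$\int\prod_iW_i^{1/(k-1)}\,dm\le1$.
\end{remark}

Both proofs use a Bellman equation. For the first assertion of each theorem
put $\mathcal A=\Delta_0$ and $\vartheta=\theta$. For the second put
$\mathcal A=\Delta_\delta$ and $\vartheta=1$. Given a bounded integrable
$f\ge0$, let $U_0=0$ and
$$
(\lambda+\varepsilon^{-1})U_{n+1}
=\max_{a\in\mathcal A}\Big[\varepsilon^{-1}\sum_ia_iJ_iU_n
+\vartheta(a)f\Big].
$$
The $U_n$ are integrable, and they increase to a function
$U^\varepsilon\le\|f\|_\infty/\lambda$ which solves
\begin{equation}\label{4.3}
\min_{a\in\mathcal A}\big[\lambda U-a\cdot\bL^\varepsilon U
-\vartheta(a)f\big]=0 .
\end{equation}
Each $U_n$ satisfies \eqref{4.3} with $\le$ in place of $=$. In the first
case this inequality implies
$\prod_i(\lambda U-L_i^\varepsilon U)_+\le f^k$. In the second it reads
$F_\delta(\lambda U-\bL^\varepsilon U)\le f$.

\medskip
\noindent{\bf Proof of Theorem \ref{thm4}.}
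The left-hand sides in (a) and \eqref{4.1} are integrals of $f$ against
finite Borel measures. So we may take $f$ continuous, with compact support,
and not identically zero. Let $U$ be a weak$^*$ limit of $U^\varepsilon$
along a sequence $\varepsilon\downarrow0$.

The $L_i^\varepsilon$ themselves generate semigroups of type (C). In case
(a), Theorem \ref{thm2} applied to them and to $U_n$ shows that
$\lambda\|U\|_p\le(p/(p-k))^{1/k}\|f\|_p$. In case (b), Lemma
\ref{iteration} applied to $U_n$ shows that
$m(U^\varepsilon>N\lambda^{\nu/p-1}\|f\|_p)\to0$. Hence
$U\le N\lambda^{\nu/p-1}\|f\|_p$.

Take $0\le\zeta\in C_0^\infty$ with integral one, and put $\phi=U*\zeta$.
For each fixed $a$, convolve the inequality contained in \eqref{4.3} with
$\zeta$. Since $\|L_i^\varepsilon\zeta-L_i\zeta\|_1\to0$, we obtain in the
limit
$$
\lambda\phi-a\cdot\bL\phi\ge\vartheta(a)\,f*\zeta
\quad\text{in }\bR^d\text{ for all }a\in\mathcal A .
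$$
As $0\le\phi\in C_b^\infty$, the martingale property gives
$$
E\int_0^\infty e^{-\lambda t}\vartheta(a_t)(f*\zeta)(x_t)\,dt
\le E\phi(x_0).
$$
Use the bounds for $U$ and shrink the support of $\zeta$ to the origin. This
proves (a) and \eqref{4.1}.

For \eqref{4.2} choose $\lambda$ so that
$N\lambda^{\nu/p}|\Omega|^{1/p}=1/4$, and put $B_n=\{\tau>n/\lambda\}$.
Estimate \eqref{4.1} applies to $x_{t+n/\lambda}$ under $P(\cdot\,|B_n)$.
With $f=I_\Omega$ it shows that $P(B_{n+1})\le P(B_n)/2$. Consequently,
$$
E\int_0^\tau f(x_t)\,dt\le e\sum_{n\ge0}P(B_n)N\lambda^{\nu/p-1}\|f\|_p
\le2eN\lambda^{\nu/p-1}\|f\|_p ,
$$
which is \eqref{4.2}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm5}.}
In the construction above take $J_i=I+\varepsilon L_i$, with $\varepsilon$
so small that these are Markov matrices. We obtain a solution $U_\lambda$ of
\eqref{4.3} with $\bL$ in place of $\bL^\varepsilon$. Along a sequence
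$\lambda\downarrow0$ the bounded functions $\lambda U_\lambda$ converge to
some $c\ge0$. Multiplying \eqref{4.3} by $\lambda$ we see that
$\sum_iL_ic\le0$. So $c$ is a constant, by irreducibility.

Take $G$ and $q$ as in Section \ref{sec2}. If $c>0$, apply Theorem
\ref{thm1} to $-U_\lambda/b$, where $b=\min\lambda U_\lambda$. This gives
$$
b^q\le\int_SG(b-\bL U_\lambda)\,dm
\le\int_SG(\lambda U_\lambda-\bL U_\lambda)\,dm\le N\int_Sf^q\,dm ,
$$
with $N=1$ and $q=k$ in the first case. Hence $c\le N^{1/q}\|f\|_q$. Finally,
by \eqref{4.3} and the stationarity of $\pi$,
$$
\int_S\vartheta(a)f\,d\pi
\le\int_S(\lambda U_\lambda-a\cdot\bL U_\lambda)\,d\pi
=\int_S\lambda U_\lambda\,d\pi\to c .
$$
Both assertions follow, since $\|f\|_q\le\|f\|_p$ in the second case. \qed

\end{document}
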